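\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\QQ}{\mathbb{Q}}
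\newcommand{\FF}{\mathbb{F}}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}

\begin{document}

\title[Subadditivity, rational powers, and the summation formula]{Subadditivity, rational powers, and the summation formula for multiplier ideals in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the subadditivity problem for Lipman's adjoint ideals. In an excellent regular local ring $R$, the containment $\adj(IJ)\subseteq \adj(I)\adj(J)$ holds for all ideals if and only if $\dim R\ls 3$ or $R$ contains $\QQ$. For multiplier ideals with rational exponents, the bound on the dimension is two. On the way we prove Lipman's vanishing conjecture in dimension three. We also show that the summation formulas of Musta\c{t}\u{a} and Takagi and the restriction theorem fail in dimension three in every positive characteristic. Finally, no rational power of $\adj(I)\adj(J)$ beyond the trivial exponent $1/2$ repairs subadditivity in all dimensions.
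\end{abstract}

\maketitle

\section{Introduction}

Rational powers and multiplier ideals are both defined by inequalities on valuations. An element $g$ of a regular local ring lies in the rational power $\overline{I^c}$ when $v(g)\gs c\,v(I)$ for all divisorial valuations $v$. It lies in the multiplier ideal $\J(I^c)$ when $v(g)+A(v)>c\,v(I)$ for all $v$, where $A(v)$ is the log discrepancy. Both definitions make sense in every characteristic. The ideal $\adj(I):=\J(I^1)$ is the \emph{adjoint} of $I$, introduced by Lipman \cite{Lip94}.

In characteristic zero, most applications of multiplier ideals rest on a few formulas. These are the subadditivity theorem of Demailly, Ein, and Lazarsfeld \cite{DEL}, the restriction theorem \cite[Theorem 9.5.1]{Laz}, and the summation formulas of Musta\c{t}\u{a} \cite{Mus} and Takagi \cite{Tak} (see also \cite{JoM}). Subadditivity, for instance, is the key step in the uniform bounds for symbolic powers of \cite{ELS}. Bisui, Das, H\`a, and Monta\~no \cite{BDHM} recently took the summation formula as a model for rational powers, and proved an analogue for invariant ideals over arbitrary fields. Here we ask whether the formulas for multiplier ideals are themselves independent of the characteristic. Their usual proofs depend on vanishing theorems of Kodaira type, which fail in characteristic $p$. The central question is the following one, recorded as open by H\"ubl and Swanson \cite{HS}.

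\begin{question}\label{Q}
Does $\adj(IJ)\subseteq\adj(I)\adj(J)$ hold for all ideals $I$ and $J$ of a regular local ring?
\end{question}

The answer is known to be affirmative for excellent rings containing $\QQ$ \cite{DEL}, \cite[Appendix A]{JM}, in dimension two \cite{TW,HS}, and for ideals generated by monomials in a regular system of parameters \cite{HS}. In positive and mixed characteristic, applications have instead used test ideals and their perfectoid analogues, which are subadditive \cite{HY,MS}. Our first theorem answers Question \ref{Q} for every excellent regular local ring. Both the positive answer in dimension three and the negative answer in higher dimension appear to be new.

\begin{headthm}[Corollary \ref{cor_low}, Theorem \ref{thm_fail}]\label{thmA}
For an excellent regular local ring $(R,\fm)$ the following are equivalent.
\begin{enumerate}[\rm (a)]
\item $\adj(IJ)\subseteq\adj(I)\adj(J)$ for all ideals $I$ and $J$.
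\item $\adj(IJ)\subseteq\overline{\adj(I)\adj(J)}$ for all $\fm$-primary ideals $I$ and $J$.
\item $\dim R\ls 3$ or $\QQ\subseteq R$.
\end{enumerate}
\end{headthm}

The counterexamples are explicit. Let $k$ be a field of characteristic $p$, let $R=k[[x,y,u,t]]$, and put
$$h=\prod_{j=1}^{6p}(u-t^{pj}),\qquad I=(u,t)^2,\qquad J=\big((x^p-uy^p)^4,\,h^{4p+1}\big).$$
Then $h^{4p-1}$ lies in $\adj(IJ)$ and is not integral over $\adj(I)\adj(J)$, see Proposition \ref{prop_four}. With fractional exponents the failure begins one dimension earlier.

\begin{headthm}[Corollary \ref{cor_low}, Theorem \ref{thm_fail}]\label{thmB}
Let $R$ be an excellent regular local ring. The containment $\J(I^bJ^c)\subseteq\J(I^b)\J(J^c)$ holds for all ideals $I,J$ and all $b,c\in\QQ_{>0}$ if and only if $\dim R\ls 2$ or $\QQ\subseteq R$.
\end{headthm}

The positive part of Theorem \ref{thmA} comes from Lipman's vanishing conjecture \cite[(2.2)]{Lip94}. This conjecture was known in dimension two, and in characteristic zero by Cutkosky's appendix to \cite{Lip94}. For sequences of blowups at closed points it is studied in \cite{Lip08,Ish}. We prove it in dimension three.

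\begin{headthm}[Theorem \ref{thm_van}]\label{thmC}
Let $R$ be an excellent regular local ring with $\dim R\ls3$. Let $Y\to\Spec R$ be a composition of blowups with regular centers, and let $I$ be an ideal with $I\cO_Y=\cO_Y(-F)$ invertible. Then $H^i(Y,\cO_Y(K_{Y/R}-F))=0$ for all $i>0$.
\end{headthm}

Our three-dimensional example also decides the other formulas mentioned above. The next theorem concerns two ideals of one ring. It does not bear on \cite[Conjecture 1.1]{BDHM}, which is about rational powers in a tensor product.

\begin{headthm}[Theorem \ref{thm_sum}]\label{thmD}
Let $R$ be a regular local ring with $\dim R\gs3$ that has characteristic $p>0$ or is unramified of mixed characteristic. Each of the following statements is false for suitable ideals $I,J$, exponent $c\in\QQ_{>0}$, and regular parameter $\ell$.
\begin{enumerate}[\rm (a)]
\item $\J((I+J)^c)\subseteq\sum_{0\ls\lambda\ls c}\J(I^{c-\lambda})\J(J^{\lambda})$ \quad {\rm(Musta\c{t}\u{a}'s formula)}.
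\item $\J((I+J)^c)=\sum_{0\ls\lambda\ls c}\J(I^{c-\lambda}J^{\lambda})$ \quad {\rm(Takagi's formula)}.
\item $\J((IS)^c)\subseteq\J(I^c)S$, where $S=R/(\ell)$ and $IS\ne0$ \quad {\rm(restriction)}.
\end{enumerate}
\end{headthm}

Rational powers measure how badly subadditivity fails. Since $\adj(IJ)\subseteq\adj(I)\cap\adj(J)$, one always has $\adj(IJ)\subseteq\overline{(\adj(I)\adj(J))^{1/2}}$. In characteristic $p$, no larger exponent works in all dimensions.

\begin{headthm}[Theorem \ref{thm_half}]\label{thmE}
Let $p$ be a prime and let $w>1/2$ be rational. Every regular local ring of characteristic $p$ and sufficiently large dimension has ideals $I$ and $J$ with
$$\adj(IJ)\not\subseteq\overline{\big(\adj(I)\adj(J)\big)^{w}}.$$
\end{headthm}

We comment on the proofs and their sources. Theorem \ref{thmC} is reduced to vanishing on a surface by means of a generic element of $I$, a device also used by Itoh \cite{Ito}. We then recast the argument of \cite{DEL} so that it needs vanishing only for $I$ and $J$ separately, on a scheme of the same dimension as $R$. The counterexamples use the divisor $x^p=uy^p$. It becomes regular after one blowup, yet it is tangent to order $p$ to every divisor $u=\alpha^p$. Purely inseparable divisors of this kind underlie the counterexamples of Cascini and Tanaka to Kawamata--Viehweg vanishing \cite{CT} and of Witaszek to the canonical bundle formula \cite{Wit}. Our counterexamples are verified directly on valuations and need no resolution of singularities.

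The paper is organized as follows. Section \ref{sec_prelim} collects the facts we use on log discrepancies. Section \ref{sec_low} proves Theorem \ref{thmC} and subadditivity in low dimension. Section \ref{sec_ex} constructs the two basic examples and proves Theorem \ref{thmD}. Section \ref{sec_class} carries them to arbitrary excellent regular local rings and completes Theorems \ref{thmA} and \ref{thmB}. Section \ref{sec_rat} proves Theorem \ref{thmE}.

\section{Multiplier ideals and rational powers}\label{sec_prelim}

In this section we fix notation and recall the valuative tools. Our main references are \cite{Lip94,HS}.

\begin{setup}\label{setup_gen}
Let $(R,\fm)$ be a regular local ring of dimension $d\gs1$. Ideals whose multiplier ideals we consider are assumed to be nonzero. A \emph{divisorial valuation} of $R$ is a positive rational multiple of the normalized valuation of a discrete valuation ring $R\subseteq V\subseteq\Quot(R)$ that is essentially of finite type over $R$. For the normalized valuation $v$ of $V$, the \emph{log discrepancy} is $A(v)=A_R(v):=1+v(\Jac_{V/R})$, where $\Jac$ denotes the Jacobian ideal. We set $A(av)=aA(v)$ for $a\in\QQ_{>0}$.
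\end{setup}

\begin{definition}
Adopt Setup \ref{setup_gen}. For ideals $I_1,\dots,I_r$ and real numbers $c_1,\dots,c_r\gs0$, set
$$\J(I_1^{c_1}\cdots I_r^{c_r}):=\Big\{g\in R\ \Big|\ v(g)+A(v)>\sum_i c_iv(I_i)\ \text{ for all divisorial } v\Big\}.$$
For $w=a/b\in\QQ_{>0}$, the \emph{rational power} $\overline{I^w}$ is $\{g\in R\mid g^b\in\overline{I^a}\}$.
\end{definition}

The ideal $\adj(I)=\J(I^1)$ agrees with the adjoint of \cite{Lip94,HS}. The following facts are standard.

\begin{proposition}\label{prop_facts}
Adopt Setup \ref{setup_gen}, and let $x_1,\dots,x_d$ be a regular system of parameters.
\begin{enumerate}[\rm (1)]
\item Let $R_1\subseteq\Quot(R)$ be a regular local ring essentially of finite type over $R$, and let $v$ be a divisorial valuation that is nonnegative on $R_1$. Then $A_R(v)=A_{R_1}(v)+v(\Jac_{R_1/R})$.
\item $A(v)\gs v(x_1)+\dots+v(x_d)$ for every divisorial valuation $v$.
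\item Given weights $a_1,\dots,a_d\in\QQ_{\gs0}$, not all zero, there is a \emph{monomial valuation} $v$ with $v(x_i)=a_i$. It is divisorial and $A(v)=\sum_i a_i$. The ideals $\{v\gs\gamma\}$ and $\{v>\gamma\}$ of $R$ are generated by monomials in $x_1,\dots,x_d$.
\item Let $Y\to\Spec R$ be projective and birational with $Y$ regular, and suppose $I_i\cO_Y=\cO_Y(-F_i)$. If all $c_i$ are integers, or if $\sum_iF_i$ has simple normal crossing support, then
$$\J(I_1^{c_1}\cdots I_r^{c_r})=\Gamma\Big(Y,\cO_Y\big(K_{Y/R}-\big\lfloor\textstyle\sum_ic_iF_i\big\rfloor\big)\Big).$$
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) see \cite[p.~201]{LS}. For (2) and (3) see \cite[Lemma 1.2, Proposition 3.2, Lemma 3.4]{HS}. In (4), the inclusion $\subseteq$ follows by testing on the prime divisors of $Y$. The inclusion $\supseteq$ follows from (1) and (2), applied to the local ring of $Y$ at the center of a valuation.
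\end{proof}

Giving every parameter weight one, we obtain
\begin{equation}\label{eq_ord}
\J(\fm^\lambda)\subseteq\{g\mid \operatorname{ord}_\fm(g)>\lambda-d\},\qquad\text{and in particular}\qquad\adj(\fm^m)\subseteq\fm^{m-d+1}.
\end{equation}
The next lemma will let us make our examples $\fm$-primary.

\begin{lemma}\label{lem_approx}
Adopt Setup \ref{setup_gen}. Let $v$ be a monomial valuation, $I$ an ideal, $c>0$, and $L\gs1$. Set $\gamma=c\,v(I)-A(v)$. For all $M\gg0$ we have $\J((I+\fm^M)^c)\subseteq\{v\gs\gamma\}+\fm^L$.
\end{lemma}

\begin{proof}
Choose $\varepsilon\in\QQ_{>0}$ such that no monomial of degree less than $L$ has value in the open interval $(\gamma-(L+d)\varepsilon,\gamma)$. Let $v'$ be the monomial valuation obtained by adding $\varepsilon$ to every weight of $v$. If $M\varepsilon\gs v(I)$, then $v'(I+\fm^M)\gs v(I)$, and so $\J((I+\fm^M)^c)\subseteq\{v'>\gamma-d\varepsilon\}$. The latter ideal is generated by monomials. Each of them either has degree at least $L$, or has $v$-value greater than $\gamma-(L+d)\varepsilon$ and hence at least $\gamma$.
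\end{proof}

\section{Vanishing and subadditivity in low dimension}\label{sec_low}

In this section we prove Theorem \ref{thmC} and the positive parts of Theorems \ref{thmA} and \ref{thmB}. We begin by isolating the vanishing that subadditivity requires.

\begin{proposition}\label{prop_sub}
Adopt Setup \ref{setup_gen}. Let $Y\to\Spec R$ be projective and birational with $Y$ regular. For a divisor $D$ on $Y$ set $M(D):=\Gamma(Y,\cO_Y(K_{Y/R}-D))\subseteq\Quot(R)$. If $H^i(Y,\cO_Y(K_{Y/R}-D_j))=0$ for all $i>0$ and $j=1,2$, then
$$M(D_1+D_2)\subseteq M(D_1)\,M(D_2).$$
\end{proposition}

\begin{proof}
Set $C(D):=\mathbf{R}\Gamma(Y,\cO_Y(D))$ and $K(D):=\mathbf{R}\Gamma(Y,\cO_Y(K_{Y/R}-D))$. These complexes are perfect because $R$ is regular. Grothendieck duality gives $K(D)\cong\mathbf{R}\mathrm{Hom}_R(C(D),R)$. Hence the dual of the cup product $C(D_1)\otimes^{\mathbf L}_RC(D_2)\to C(D_1+D_2)$ is a map
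$$K(D_1+D_2)\longrightarrow K(D_1)\otimes^{\mathbf L}_RK(D_2).$$
By hypothesis $K(D_j)\cong M(D_j)$ for $j=1,2$. Taking $H^0$ and multiplying, we obtain $R$-linear maps
$$M(D_1+D_2)\longrightarrow M(D_1)\otimes_RM(D_2)\longrightarrow M(D_1)\,M(D_2).$$
After tensoring with $\Quot(R)$, the cup product and the duality pairing both become multiplication in $\Quot(R)$. The composite therefore becomes the identity of $\Quot(R)$, so it is an inclusion of submodules of $\Quot(R)$.
\end{proof}

We use two published theorems, valid in all characteristics.

\begin{theorem}[{\cite[Theorem 10.4]{Kol}; cf.\ \cite[Theorem 2.3]{Lip78}}]\label{thm_surf}
Let $S$ be a regular integral scheme of dimension two, projective and birational over the spectrum of an excellent local domain. If $N$ is a $\QQ$-divisor on $S$ of nonnegative degree on every curve in the closed fiber, then $H^1(S,\omega_S(\lceil N\rceil))=0$.
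\end{theorem}

\begin{theorem}[{\cite[Proposition 4.4]{CP08}, \cite[Section 4]{CP19}}]\label{thm_princ}
A nonzero ideal sheaf on an excellent regular integral scheme of dimension at most three becomes invertible after a finite sequence of blowups with regular centers.
\end{theorem}

The following is the main result of this section.

\begin{theorem}\label{thm_van}
Adopt Setup \ref{setup_gen} with $R$ excellent and $d\ls3$. Let $\pi:Y\to\Spec R$ be a composition of blowups with regular centers, and suppose that $\cL=I\cO_Y$ is invertible. Then $H^i(Y,\cL(K_{Y/R}))=0$ for all $i>0$.
\end{theorem}

\begin{proof}
Since the centers are regular, $\mathbf{R}\Gamma(Y,\cO_Y)=R$. By duality,
\begin{equation}\label{eq_GR}
H^i(Y,\cO_Y(K_{Y/R}))=0\qquad\text{for } i>0.
\end{equation}
Write $I=(f_1,\dots,f_r)$ and set $R'=R[T_1,\dots,T_r]_{\fm R[T]}$. This is an excellent regular local ring of dimension $d$, faithfully flat over $R$. Let $\pi':Y'\to\Spec R'$ and $\cL'$ be the base changes of $\pi$ and $\cL$. By flat base change, \eqref{eq_GR} holds on $Y'$, and it suffices to prove the theorem on $Y'$.

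Let $S\subset Y'$ be the zero scheme of the section $\sum_iT_if_i$ of $\cL'$. If $S$ is empty, then $\cL'\cong\cO_{Y'}$ and we are done. Assume that $S\neq\emptyset$. The zero scheme of the same section in $Y\times\mathbb{A}^r$ is the total space of the vector bundle $\ker(\cO_Y^r\to\cL)$. This total space is regular and integral, and it dominates $Y$. The scheme $S$ is a localization of it. Thus $S$ is a regular integral Cartier divisor, and its generic point lies over the generic point of $\Spec R$, where $\pi$ is an isomorphism. Consequently $S$ is projective and birational over $\pi'(S)=\Spec(R'/P)$, where $P$ is a prime of height one.

We claim that $H^i(S,\omega_S)=0$ for $i>0$. If $\dim R'/P\ls1$, then $S$ is affine. If $\dim R'/P=2$, then the fibers have dimension at most one, and the claim is Theorem \ref{thm_surf} with $N=0$. The theorem now follows from \eqref{eq_GR} and the adjunction sequence
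$$0\longrightarrow\cO_{Y'}(K_{Y'/R'})\longrightarrow\cL'(K_{Y'/R'})\longrightarrow\omega_S\longrightarrow0.\qedhere$$
\end{proof}

\begin{corollary}\label{cor_low}
Adopt Setup \ref{setup_gen} with $R$ excellent, and let $I,J$ be ideals.
\begin{enumerate}[\rm (1)]
\item If $d\ls3$, then $\adj(IJ)\subseteq\adj(I)\adj(J)$.
\item If $d\ls2$, then $\J(I^bJ^c)\subseteq\J(I^b)\J(J^c)$ for all $b,c\in\QQ_{>0}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm_princ} to $IJ$. On the resulting model $Y$ both ideals are invertible, say $I\cO_Y=\cO_Y(-F_1)$ and $J\cO_Y=\cO_Y(-F_2)$. Part (1) follows from Theorem \ref{thm_van}, Proposition \ref{prop_sub}, and Proposition \ref{prop_facts}(4).

For (2), further blowups at closed points make the support of $F_1+F_2$ a simple normal crossing divisor. The divisors $D_1=\lfloor bF_1\rfloor$ and $D_2=\lfloor cF_2\rfloor$ satisfy the hypothesis of Proposition \ref{prop_sub}. For $d=2$ this is Theorem \ref{thm_surf} with $N=-bF_1$ and $N=-cF_2$, and for $d=1$ it is trivial. Since $\lfloor bF_1+cF_2\rfloor\gs D_1+D_2$, the result follows.
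\end{proof}

\section{Counterexamples and the summation formula}\label{sec_ex}

In this section we construct the two basic examples and prove Theorem \ref{thmD}. We work in the following setup, which is available whenever $R$ has characteristic $p$ or is unramified of mixed characteristic.

\begin{setup}\label{setup_ex}
Adopt Setup \ref{setup_gen} with $d\gs3$ and residue characteristic $p>0$. Assume that $x,u,t,z_1,\dots,z_{d-3}$ is a regular system of parameters with $p\in xR$. Let $\overline R=R/(x,z_1,\dots,z_{d-3})$. For $g\in R$, let $o(g)$ be the order of the image of $g$ in the regular local ring $\overline R$. For an ideal $I$, let $o(I)$ be the minimum of $o$ on $I$. Fix an integer $m\gs1$ and set
$$n=3pm,\qquad \ell_j=u-t^{pj}\quad(1\ls j\ls n),\qquad h=\ell_1\cdots\ell_n .$$
\end{setup}

Note that $o(IJ)=o(I)+o(J)$ and $o(\overline I)=o(I)$. Also $o(h)=n$ and $h\in(u,t)^n$. Hence
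\begin{equation}\label{eq_room}
m\,v((u,t))\ls\tfrac1{3p}\,v(h)\qquad\text{for every divisorial valuation } v.
\end{equation}
We need three lemmas. The first converts conditions along the $\ell_j$ into a bound for $o$.

\begin{lemma}\label{lem_AR}
Adopt Setup \ref{setup_ex} and let $k\gs1$. There is an integer $T\gs n$ such that $o(g)\gs nk$ for every $g\in\bigcap_{j=1}^n\big((x,z_1,\dots,z_{d-3},\ell_j^k)+\fm^T\big)$.
\end{lemma}

\begin{proof}
The $\ell_j$ are pairwise nonassociate prime elements of $\overline R$, so $\overline R/(h^k)$ embeds in $\bigoplus_j\overline R/(\ell_j^k)$. By the Artin--Rees lemma, for $T\gg0$ the image of such a $g$ lies in $(h^k)+\fm^{nk}\overline R=\fm^{nk}\overline R$.
\end{proof}

In the next two lemmas, $y_0$ is either $t$ or $z_1$, the integer $N$ is positive, and
$$y=y_0^N,\qquad F=x^p-uy^p.$$
The first of them says that $F$ is mildly singular. The second says that $F$ is tangent to each $\ell_j$ to order $p$.

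\begin{lemma}\label{lem_upper}
For $\frac1p\ls c\ls1$ and every divisorial valuation $v$ we have
$$c\,v(F)\ls A(v)+\big((pc-1)N-1\big)v(y_0).$$
\end{lemma}

\begin{proof}
Set $\rho=\min\{v(x),v(y)\}$ and $\phi=v(F)-p\rho\gs0$. We claim that
\begin{equation}\label{eq_A}
A(v)\gs\rho+v(y_0)+\phi .
\end{equation}
If $\phi=0$, this follows from $A(v)\gs v(x)+v(y_0)$. Suppose that $\phi>0$. Then $v(x)\gs v(y)=\rho$, since otherwise $v(F)=p\,v(x)$. Put $\xi=x/y$, so that $\phi=v(\xi^p-u)$. The ring $R[\xi]/(\xi^p-u)$ is finite over $R$, and its only maximal ideal is $(\fm,\xi)$. The center of $v$ on $R[\xi]$ contains $\xi^p-u$, so $v$ is nonnegative on $R_1=R[\xi]_{(\fm,\xi)}$. This ring is regular with parameters $\xi,\ \xi^p-u,\ t,\ z_1,\dots,z_{d-3}$, and $\Jac_{R_1/R}=(y)$. Now \eqref{eq_A} follows from Proposition \ref{prop_facts}(1) and (2).

Finally, $c\,v(F)\ls pc\rho+\phi\ls A(v)+(pc-1)\rho-v(y_0)$, and $\rho\ls Nv(y_0)$.
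\end{proof}

\begin{lemma}\label{lem_tangent}
Set $x_j=x-t^jy$. Let $v$ be a divisorial valuation and let $s>0$. If $v(x_j)=v(y)+s$, $v(\ell_j)=ps$, and $v(y)\gs(p-1)s$, then $v(F)\gs p\,v(y)+ps$.
\end{lemma}

\begin{proof}
Expanding $x^p=(x_j+t^jy)^p$ gives
$$F=x_j^p-\ell_jy^p+p\,x_jG\qquad\text{with } G\in(x_j,y)^{p-1}.$$
The first two terms have value $p\,v(y)+ps$. Since $p\in(x)\subseteq(x_j,y)$, we have $v(p)\gs v(y)$. So the last term has value at least $p\,v(y)+v(y)+s\gs p\,v(y)+ps$.
\end{proof}

We now give the example with integer exponents.

\begin{proposition}\label{prop_four}
Adopt Setup \ref{setup_ex} with $d\gs4$. Let $y=z_1$ and set
$$F=x^p-uy^p,\qquad J=(F^4,h^{4p+1}),\qquad g=h^{4p-1}.$$
Then $g\in\adj((u,t)^mJ)$, and $o(\adj(J+\fm^M))\gs o(g)$ for $M\gg0$. In particular, if $m\gs2$, then $g$ is not integral over $\adj((u,t)^m)\adj(J)$.
\end{proposition}

\begin{proof}
Let $v$ be a divisorial valuation. Lemma \ref{lem_upper} with $N=1$ and $c=2/p$ gives $\frac2pv(F)\ls A(v)$. A minimum is at most any convex combination, so
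$$v(J)\ls\tfrac1{2p}v(F^4)+\big(1-\tfrac1{2p}\big)v(h^{4p+1})=\tfrac2pv(F)+\big(4p-1-\tfrac1{2p}\big)v(h).$$
Together with \eqref{eq_room}, this yields
$$m\,v((u,t))+v(J)\ls A(v)+v(g)-\tfrac1{6p}v(h).$$
If $v(h)>0$, the left side is therefore less than $A(v)+v(g)$. If $v(h)=0$, the left side is zero and the same strict inequality holds. Thus $g\in\adj((u,t)^mJ)$.

Next fix $j$. Let $v_j$ be the monomial valuation in the parameters $x_j,y,\ell_j,t,z_2,\dots,z_{d-3}$ with
$$v_j(x_j)=p+\tfrac14,\qquad v_j(y)=p-\tfrac34,\qquad v_j(\ell_j)=p,$$
and all other weights zero. Lemma \ref{lem_tangent} with $s=1$ gives $v_j(F)\gs p(p+\frac14)$. Hence $v_j(J)\gs p(4p+1)$. As $A(v_j)=3p-\frac12$, we get
$$v_j(J)-A(v_j)\gs p(4p-2)+\tfrac12 .$$
A monomial of at least this value is divisible by $x_j$, by $y$, or by $\ell_j^{4p-1}$. Take $T$ from Lemma \ref{lem_AR} with $k=4p-1$. By Lemma \ref{lem_approx}, for $M\gg0$ and all $j$,
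$$\adj(J+\fm^M)\subseteq(x,y,\ell_j^{4p-1})+\fm^T.$$
Therefore $o(\adj(J+\fm^M))\gs n(4p-1)=o(g)$.

For the last statement, note that $\adj(J)\subseteq\adj(J+\fm^M)$. Also $\adj((u,t)^m)\subseteq(u,t)$ for $m\gs2$, as one sees by giving $u$ and $t$ weight one. So $o(\adj((u,t)^m)\adj(J))>o(g)$.
\end{proof}

In dimension three, a high power of $t$ takes the place of the missing variable $y$.

\begin{proposition}\label{prop_three}
Adopt Setup \ref{setup_ex}. Take $T$ from Lemma \ref{lem_AR} with $k=1$, and set
$$s=3(T+d),\qquad N=3ps,\qquad e=\tfrac23N-1,\qquad c_0=\tfrac1{3p},$$
$$F=x^p-ut^{Np},\qquad f=F^5h^{3p-1},\qquad g=t^eh.$$
There is a rational number $0<c_1<c_0$ such that:
\begin{enumerate}[\rm (1)]
\item $g\in\J((u,t)^mf^c)$ for all $0\ls c<c_0$;
\item $o\big(\J(((f)+\fm^M)^{c_1})\big)\gs o(g)$ for $M\gg0$, and hence $o(\J(f^{c_1}))\gs o(g)$;
\item $o(\J(f^{c_0}))>o(g)$.
\end{enumerate}
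\end{proposition}

\begin{proof}
Here $y=t^N$ and $o(g)=e+n$. Lemma \ref{lem_upper}, applied with exponent $\frac5{3p}$, gives $\frac5{3p}v(F)\ls A(v)+e\,v(t)$ for every divisorial $v$. By \eqref{eq_room},
$$m\,v((u,t))+c_0v(f)\ls A(v)+e\,v(t)+v(h)=A(v)+v(g).$$
If $v(f)>0$, the inequality becomes strict when $c_0$ is replaced by $c<c_0$. If $v(f)=0$, then $v(h)=0$ and the left side is zero. This proves (1).

Let $v_0$ be the monomial valuation with $v_0(x)=N$, $v_0(t)=1$, and all other weights zero. Then $v_0(f)\gs5Np$ and $A(v_0)=N+1$, so
$$c_0v_0(f)-A(v_0)\gs e.$$
For $1\ls j\ls n$, let $v_j$ be the monomial valuation in $x_j,\ell_j,t,z_1,\dots,z_{d-3}$ with weights $N+s,\ ps,\ 1,\dots,1$. Lemma \ref{lem_tangent} gives $v_j(F)\gs p(N+s)$, and $A(v_j)=N+(p+1)s+d-2$. Hence
$$c_0v_j(f)-A(v_j)\gs\tfrac53(N+s)+\big(p-\tfrac13\big)s-A(v_j)=\tfrac23N+\tfrac s3-d+2=e+T+3.$$
Choose a rational $0<c_1<c_0$ such that $c_1v_0(f)-A(v_0)>e-1$ and $c_1v_j(f)-A(v_j)\gs e+T+1$ for all $j\gs1$.

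Let $g'\in\J(((f)+\fm^M)^{c_1})$ with $M\gg0$, and put $\epsilon=0$; or let $g'\in\J(f^{c_0})$, and put $\epsilon=1$. In the first case apply Lemma \ref{lem_approx} to $v_0$, and in the second apply the definition of $\J$ to $v_0$. Either way we can write
$$g'=xa+t^{e+\epsilon}b+r\qquad\text{with } a,b\in R \text{ and } r\in\fm^N.$$
For $j\gs1$ all weights of $v_j$ are at least one, so $v_j((f)+\fm^M)=v_j(f)$ for $M\gg0$. Thus $v_j(g')\gs e+T+1$ in both cases.

Since $x=x_j+t^{N+j}$, we have $v_j(xa+r)\gs N=e+1+ps\gs e+T+1$. It follows that $v_j(b)\gs T$. Therefore
$$b\in(x_j,\ell_j)+\fm^T=(x,\ell_j)+\fm^T\qquad\text{for all } j,$$
and $o(b)\gs n$ by Lemma \ref{lem_AR}. As $N\gs e+1+n$, we conclude that $o(g')\gs e+\epsilon+n$. This proves (2) and (3).
\end{proof}

We are ready to prove Theorem \ref{thmD}.

\begin{theorem}\label{thm_sum}
Let $R$ be as in Setup \ref{setup_ex}. Then each of the statements {\rm(a)}, {\rm(b)}, {\rm(c)} of Theorem \ref{thmD} fails in $R$.
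\end{theorem}

\begin{proof}
We use Proposition \ref{prop_three} with $m=d+1$.

(a) Let $I=(f)$, $J=\fm^M$, and $c=c_0+d/M$, where $M\gg0$. For every divisorial $v$,
$$c\,v(I+J)\ls\big(c-\tfrac mM\big)v(I)+\tfrac mM\,v(J)\ls\big(c_0-\tfrac1M\big)v(f)+m\,v((u,t)).$$
So $g\in\J((I+J)^c)$ by Proposition \ref{prop_three}(1). We claim that every summand $\J(f^{c-\lambda})\J(\fm^{M\lambda})$ has $o$-value greater than $o(g)$.
\begin{itemize}
\item If $M\lambda\ls d$, then $c-\lambda\gs c_0$, and Proposition \ref{prop_three}(3) applies.
\item If $M\lambda>d$ and $c-\lambda\gs c_1$, then the first factor has $o$-value at least $o(g)$ by Proposition \ref{prop_three}(2). The second factor lies in $\fm$ by \eqref{eq_ord}.
\item If $c-\lambda<c_1$, then by \eqref{eq_ord} the second factor has order greater than $M(c_0-c_1)-d$. This exceeds $o(g)$ for $M\gg0$.
\end{itemize}
Hence $g$ does not lie in the sum.

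(b) Let $c=c_1$ and $K=\lceil2/c\rceil$, so that $2\ls Kc\ls3\ls m$. Let $I=(u^Kf)$ and $J=(t^Kf)$. Then $c\,v(I+J)=Kc\,v((u,t))+c\,v(f)$, and so $g\in\J((I+J)^c)$. For each $\lambda$, one of $K(c-\lambda)$ and $K\lambda$ is at least one. Thus $\J(I^{c-\lambda}J^\lambda)$ lies in $\J(uf^c)=u\J(f^c)$ or in $\J(tf^c)=t\J(f^c)$. Both ideals have $o$-value greater than $o(g)$.

(c) Let $S=R/(u-t)$, $I=(f)$, and $c=c_1$. In $S$ we have $F=x^p-t^{Np+1}$, and $h$ is a unit multiple of $t^n$. We repeat the proof of Lemma \ref{lem_upper} in $S$. The element $\xi^p-t$ is still a regular parameter of $S[\xi]_{(\fm,\xi)}$, so we obtain \eqref{eq_A} without the term $v(y_0)$. This gives $\frac5{3p}v(F)\ls A_S(v)+(e+1)v(t)$, and therefore
$$c_0v(f)\ls A_S(v)+(e+1+n-m)\,v(t)$$
for every divisorial valuation $v$ of $S$. As $c_1<c_0$, it follows that $t^{e+1+n-m}\in\J((fS)^{c_1})$. On the other hand, by Proposition \ref{prop_three}(2), the image of $\J(f^{c_1})$ in the discrete valuation ring $\overline R/(u-t)$ lies in $(t^{e+n})$. Since $m\gs2$, we conclude that $t^{e+1+n-m}\notin\J(f^{c_1})S$.
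\end{proof}

\section{The classification}\label{sec_class}

This section completes the proofs of Theorems \ref{thmA} and \ref{thmB}. A ramified regular local ring need not satisfy Setup \ref{setup_ex}, so we first pass to an infinitely near point that does. The passage costs a fixed Jacobian factor, which our examples absorb because $m$ is arbitrary. The next lemma is an instance of N\'eron's desingularization along a curve.

\begin{lemma}\label{lem_point}
Adopt Setup \ref{setup_gen} with $R$ excellent, $d\gs3$, and residue characteristic $p>0$. There are a composition $X\to\Spec R$ of blowups at closed points and a closed point $P\in X$ with the following properties. The ring $R'=\cO_{X,P}$ has dimension $d$ and admits parameters as in Setup \ref{setup_ex}. For these parameters, a generator $\delta$ of $\Jac_{R'/R}$ satisfies $o(\delta)<\infty$.
\end{lemma}

\begin{proof}
If $p=0$ in $R$, take $X=\Spec R$. Otherwise let $\varpi$ be a prime element dividing $p$. The regular locus of $R/(\varpi)$ is open and dense. So there is a prime $Q\ni\varpi$ with $\dim R/Q=1$ such that $(R/(\varpi))_Q$ is regular; that is, $\varpi\notin Q^2R_Q$.

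The normalization of $R/Q$ is finite. Hence finitely many blowups at closed points make the strict transform of the curve $V(Q)$ regular. Let $R_0$ be the local ring of the ambient scheme at a closed point of this strict transform. Choose regular parameters $x_1,\dots,x_{d-1},t$ of $R_0$ such that $Q_0=(x_1,\dots,x_{d-1})$ defines the curve. Since $(R_0)_{Q_0}=R_Q$, we have $\varpi\in Q_0\setminus Q_0^2$. As $R_0/Q_0$ is a discrete valuation ring with uniformizer $t$, we can write
$$\varpi\equiv t^k\sum_ib_ix_i\pmod{Q_0^2},$$
where $k\gs0$ and some $b_i$ is a unit.

Blow up $k+1$ more times, each time at the corresponding closed point of the curve. The resulting local ring $R'$ has regular parameters $t$ and $x_i'=x_i/t^{k+1}$. The curve is defined in $R'$ by $Q'=(x_1',\dots,x_{d-1}')$. The element $x:=\varpi/t^{2k+1}$ lies in $R'$ and is congruent to $\sum_ib_ix_i'$ modulo $Q'^2$. So we may write $Q'=(x,u,z_1,\dots,z_{d-3})$, and $p\in xR'$. The blowups are isomorphisms at the generic point of the curve. Thus $\delta\notin Q'$, and $o(\delta)<\infty$.
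\end{proof}

\begin{theorem}\label{thm_fail}
Adopt Setup \ref{setup_gen} with $R$ excellent of residue characteristic $p>0$ and $d\gs3$. There are $\fm$-primary ideals $I,J$ and $c\in\QQ_{>0}$ such that
$$\J(IJ^c)\not\subseteq\overline{\adj(I)\,\J(J^c)}.$$
If $d\gs4$, one can take $c=1$.
\end{theorem}

\begin{proof}
Take $X$, $P$, $(R',\fm')$, and $\delta$ from Lemma \ref{lem_point}, and fix $m\gs o(\delta)+d$. Set $\fa=\fm'^{\,m}$. Apply Proposition \ref{prop_four} to $R'$ if $d\gs4$, and Proposition \ref{prop_three} if $d=3$. We obtain an $\fm'$-primary ideal $\fb$, an exponent $c$ (equal to $1$ if $d\gs4$), and an element $g\in\J(\fa\fb^c)$ with $o(\J(\fb^c))\gs o(g)$ and $o(g)<\infty$. By \eqref{eq_ord}, $o(\adj(\fa))\gs m-d+1>o(\delta)$. Hence
\begin{equation}\label{eq_robust}
\delta\,\J(\fa\fb^c)\not\subseteq\overline{\adj(\fa)\,\J(\fb^c)}.
\end{equation}

If $X=\Spec R$, we are done. Otherwise, view $\fa$, $\fb$, and the three multiplier ideals in \eqref{eq_robust} as ideal sheaves on $X$ that are trivial away from $P$. Write $K=K_{X/R}$, and let $E$ be an effective exceptional divisor with $-E$ ample. Choose $N\gg0$ with $cN\in\mathbb{Z}$ such that the sheaves
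$$\fa(-NE),\qquad\fb(-NE),\qquad\J(\fa\fb^c)\big(K-(1+c)NE\big)$$
are globally generated. Then $I=\Gamma(X,\fa(-NE))$ and $J=\Gamma(X,\fb(-NE))$ are $\fm$-primary ideals of $R$.

Every divisorial valuation $v$ of $R$ has a center on $X$. It satisfies
$$v(I)=v(\fa)+Nv(E),\qquad v(J)=v(\fb)+Nv(E),\qquad A_R(v)=A_X(v)+v(K),$$
where $A_X$ is computed in the local ring at the center. Substituting these into the definition of multiplier ideals gives
\begin{align*}
\adj(I)&=\Gamma\big(X,\adj(\fa)(K-NE)\big),\\
\J(J^c)&=\Gamma\big(X,\J(\fb^c)(K-cNE)\big),\\
\J(IJ^c)&=\Gamma\big(X,\J(\fa\fb^c)(K-(1+c)NE)\big).
\end{align*}
Let $\eta\in R'$ be a local equation of $(1+c)NE$. By global generation, $\J(IJ^c)R'=\delta^{-1}\eta\,\J(\fa\fb^c)$. Moreover, $\adj(I)\J(J^c)R'\subseteq\delta^{-2}\eta\,\adj(\fa)\J(\fb^c)$. Suppose that $\J(IJ^c)$ were integral over $\adj(I)\J(J^c)$. Extending to $R'$ and multiplying by $\delta^2\eta^{-1}$ would then contradict \eqref{eq_robust}.
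\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
If $\QQ\subseteq R$, then subadditivity holds for all exponents by \cite{DEL} and \cite[Appendix A]{JM}. In the stated low dimensions it holds by Corollary \ref{cor_low}. If $R$ does not contain $\QQ$, then its residue characteristic is positive, and Theorem \ref{thm_fail} provides counterexamples in all the remaining dimensions. The implication (a)$\Rightarrow$(b) of Theorem \ref{thmA} is trivial.
\end{proof}

\section{Rational powers of products of adjoints}\label{sec_rat}

In this section we prove Theorem \ref{thmE}. The idea is to use many inseparable divisors at once, so that their tangencies add up.

\begin{setup}\label{setup_half}
Adopt Setup \ref{setup_gen} with $\FF_p\subseteq R$. Let $q\gs3$ be a power of $p$, and assume $d\gs3q-1$. Let $u,t$ and $x_i,y_i,z_i$, for $1\ls i\ls q-1$, be part of a regular system of parameters. Let $\overline R$ be the quotient of $R$ by all the parameters except $u$ and $t$, and define $o$ as before. Set $F_i=x_i^q-uy_i^q$.
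\end{setup}

\begin{lemma}\label{lem_many}
Adopt Setup \ref{setup_half}. For every divisorial valuation $v$,
$$\frac2q\sum_iv(F_i)+\sum_iv(z_i)\ls A(v).$$
\end{lemma}

\begin{proof}
Set $\rho_i=\min\{v(x_i),v(y_i)\}$, $\phi_i=v(F_i)-q\rho_i\gs0$, and $\Sigma=\{i\mid\phi_i>0\}$. If $\Sigma$ is empty, the lemma follows from Proposition \ref{prop_facts}(2). Otherwise, renumber the pairs $(x_i,y_i)$ so that $\phi_1$ is the largest of the $\phi_i$.

For $i\in\Sigma$ put $\xi_i=x_i/y_i$. As in the proof of Lemma \ref{lem_upper}, we have $v(y_i)=\rho_i$ and $v(\xi_i^q-u)=\phi_i$. Moreover, $v$ is nonnegative on the localization $R_1$ of $R[\xi_i\mid i\in\Sigma]$ at the ideal generated by $\fm$ and the $\xi_i$. The ring $R_1$ is regular, with $\Jac_{R_1/R}=(\prod_{i\in\Sigma}y_i)$. The following elements form part of a regular system of parameters of $R_1$:
$$\xi_1^q-u;\qquad \xi_i-\xi_1\ \ (i\in\Sigma,\ i\ne1);\qquad x_i\ \ (i\notin\Sigma);\qquad\text{all } y_i\text{ and } z_i.$$
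From $(\xi_i-\xi_1)^q=(\xi_i^q-u)-(\xi_1^q-u)$ we get $v(\xi_i-\xi_1)\gs\phi_i/q$. So Proposition \ref{prop_facts}(1) and (2) give
$$A(v)\gs2\sum_i\rho_i+\phi_1+\frac1q\sum_{i\ne1}\phi_i+\sum_iv(z_i).$$
There are $q-2$ indices $i\ne1$, and $\phi_i\ls\phi_1$ for each of them. Hence $\phi_1\gs\frac2q\phi_1+\frac1q\sum_{i\ne1}\phi_i$. It follows that $A(v)\gs2\sum_i\rho_i+\frac2q\sum_i\phi_i+\sum_iv(z_i)$, which is the assertion.
\end{proof}

Since $\frac{q}{2(q-1)}\to\frac12$ as $q\to\infty$, the next theorem implies Theorem \ref{thmE}.

\begin{theorem}\label{thm_half}
Adopt Setup \ref{setup_half}. For every rational $w>\frac q{2(q-1)}$ there are ideals $I,J\subseteq R$ such that $\adj(IJ)\not\subseteq\overline{(\adj(I)\adj(J))^w}$.
\end{theorem}

\begin{proof}
Let $n$ be a positive multiple of $q$, and let $m=(1-\frac2q)n$. Set $\ell_j=u-t^{qj}$ and $h=\ell_1\cdots\ell_n$, and define
$$f=h\,F_1\cdots F_{q-1},\qquad I=\fm^m,\qquad J=\big(f,\ z_1^q,\dots,z_{q-2}^q,\ z_{q-1}^{q^2}\big).$$

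We first show that $h\in\adj(IJ)$. Put $c=\frac2q-\frac1{q^2}$, so that $c+\frac{q-2}q+\frac1{q^2}=1$. Let $v$ be a divisorial valuation. A convex combination of the values of the generators of $J$ gives $v(J)\ls c\,v(f)+\sum_iv(z_i)$. Also $v(I)\ls(1-\frac2q)v(h)$, because $h\in\fm^n$. By Lemma \ref{lem_many},
$$v(I)+v(J)\ls A(v)+v(h)-\tfrac1{q^2}v(f).$$
If $v(f)>0$, the left side is less than $A(v)+v(h)$. If $v(f)=0$, the left side is zero. Thus $h\in\adj(IJ)$.

Next fix $j$, and replace the parameters $u$ and $x_i$ by $\ell_j$ and $x_i-t^jy_i$. Let $v_j$ be the monomial valuation in the new parameters with
$$v_j(x_i-t^jy_i)=1,\qquad v_j(\ell_j)=v_j(z_1)=\dots=v_j(z_{q-2})=q,\qquad v_j(z_{q-1})=1,$$
and all other weights zero. Since $F_i=(x_i-t^jy_i)^q-\ell_jy_i^q$, we have $v_j(f)\gs q+(q-1)q=q^2$. Hence $v_j(J)=q^2$. On the other hand,
$$A(v_j)=(q-1)+q+(q-2)q+1=q^2.$$
Therefore $\adj(J)\subseteq\{v_j>0\}$, and so $\adj(J)\overline R\subseteq\ell_j\overline R$. This holds for all $j$. Consequently $\adj(J)\overline R\subseteq h\overline R$ and $o(\adj(J))\gs n$.

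Combining this with \eqref{eq_ord}, every element of $\overline{(\adj(I)\adj(J))^w}$ has $o$-value at least
$$w\,(n+m-d+1)=w\Big(\tfrac{2(q-1)}q\,n-d+1\Big).$$
For $n\gg0$ this number is greater than $n=o(h)$.
\end{proof}

Our counterexamples all use two different ideals, and they leave the following special case undecided.

\begin{question}
Let $R$ be an excellent regular local ring of positive residue characteristic with $\dim R\gs4$. Does $\adj(I^n)\subseteq\adj(I)^n$ hold for every ideal $I$ and every $n\gs1$?
\end{question}

\end{document}
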